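# One public coin suffices: uniform equilibria in multiplayer stochastic games

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every finite stochastic game, with any number of players and arbitrary payoffs, has a uniform sunspot equilibrium payoff. One public coin toss per stage is enough. More generally, every finite stochastic game with no deterministic cycle of nonabsorbing states has a uniform Nash equilibrium payoff. The proof builds on Solan's decomposition of a stochastic game into communicating sets.

## 1. Introduction

A finite stochastic game has a set $I$ of $n$ players, a finite state set $S$, finite action sets $A_i$ with product $A$, payoffs $u:S\times A\to[0,1]^I$, and transitions $q:S\times A\to\Delta(S)$. Players observe states and realized actions. Let $\gamma^N(s,\sigma)$ be the expected average payoff over the first $N$ stages, from state $s$ under the strategy profile $\sigma$.

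A vector $z$ is a *uniform equilibrium payoff* at $s$ if for every $\varepsilon>0$ there are $\sigma$ and $N_0$ such that
$$\gamma_i^N(s,\sigma_i',\sigma_{-i})-\varepsilon\le z_i\le\gamma^N_i(s,\sigma)+\varepsilon\qquad\text{for all } N\ge N_0,\ i\in I,\ \sigma_i'. \tag{1}$$
It is a *uniform sunspot equilibrium payoff* if this holds in the extended game in which, before each stage, everyone observes a fresh uniform random number in $[0,1]$.

### Previous results

Uniform equilibrium payoffs exist in zero-sum games (Mertens and Neyman [3]), two-player games (Vieille [17]), and three-player absorbing games (Solan [9]). The general case is open.

For arbitrary finite games, Solan and Vieille [15] proved existence with a correlation device that sends *private* signals depending on its earlier signals. They obtained a stationary device for positive recursive games, in which nonabsorbing payoffs are zero and absorbing payoffs are positive. Neyman [6] recently obtained lim-average equilibria, which need not be uniform, when mixed actions are observable.

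Whether *public* signals always suffice has remained open. Munk and Solan [4] state this as the goal of a research project. The known cases include:

- quitting games and positive recursive general quitting games (Solan and Solan [11, 12]);
- two further classes of positive recursive absorbing games [4];
- stopping games, where a conditionally atomless filtration can replace the signals (Simon, Solan and Tomkowicz [8]).

The strongest result I know of for games with many states is announced by Solan and Vieille in [16]: public correlation suffices in all *positive recursive* stochastic games. I have not seen the companion paper containing that proof.

### New results

A state is *absorbing* if no action profile can leave it. A *deterministic cycle* is a sequence of nonabsorbing states $s_1,\dots,s_k,s_{k+1}=s_1$, with $k\ge1$, together with action profiles $a^l$ such that $q(s_{l+1}\mid s_l,a^l)=1$ for all $l$.

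**Theorem 1.** *Every finite stochastic game with no deterministic cycle has a uniform equilibrium payoff at every state.*

**Theorem 2.** *Every finite stochastic game has a uniform sunspot equilibrium payoff at every state. Existence holds even if the public signal is a single independent coin toss per stage, with any fixed bias in $(0,1)$.*

**Theorem 3.** *Take any finite stochastic game with $n\ge 2$, and let two of the players each attach a publicly observed bit to their actions, with no effect on payoffs or transitions. The resulting game has a uniform equilibrium payoff at every state.*

Theorem 2 settles the sunspot problem. Theorems 1 and 3 concern ordinary Nash equilibrium, with no device. A result like Theorem 3 was known for positive recursive general quitting games [13]. We do not settle Nash existence for general games with deterministic cycles, such as quitting games.

### Method and credits

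The central idea comes from Solan's paper on acceptable strategy profiles [10]. He attaches to each state a set $E(s)$ of one-shot profiles tied to the min-max values, and groups the states into sets that communicate under $E$. In each such set, the players can either stay with individually rational payoffs, or leave without lowering the expected min-max values. Sets of the second kind cannot feed into one another forever.

In [10] this yields high payoffs rather than equilibrium. We run the decomposition with different sets $E(s)$, which depend on a tentative continuation payoff. It then yields a piece of play that makes progress toward states already solved, at an incentive cost negligible relative to that progress. An induction on the number of states assembles the pieces. General payoffs are handled by a minimax lemma on robust replies (Lemma 5) and a separation argument (Lemma 9, Case 3).

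Several other ideas are borrowed:

- orbits of continuation payoffs [14, 16];
- tests on a player's accumulated advantage [7];
- identification of a deviator [1];
- exits by an indifferent player, combined with public lotteries [11];
- player-specific discount rates [15];
- solvable states and communication by perturbations [17];
- noise as a substitute for a device [8].

## 2. Preliminaries

Vector inequalities are coordinatewise, and $\|\cdot\|$ is the maximum norm. Let $X=\prod_i\Delta(A_i)$, and extend functions on $A$ multilinearly to $X$. For $x\in X$, write $x[\xi_i]$ for $x$ with player $i$'s component replaced by $\xi_i$. Define $x[\xi_j,a_i]$ likewise. For a function $\varphi$ on $S$, put
$$P\varphi(s,x)=\sum_{s'}q(s'\mid s,x)\varphi(s').$$

Let $v_i^\lambda$ be player $i$'s min-max value at discount rate $\lambda\in(0,1)$, with the opponents randomizing independently. We use the following facts from Neyman [5].

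- $v_i^\lambda(s)=\min_{x_{-i}}\max_{a_i}\big(\lambda u_i+(1-\lambda)Pv_i^\lambda\big)(s,a_i,x_{-i})$.
- The limit $v_i=\lim_{\lambda\to0}v_i^\lambda$ exists.
- For every $\varepsilon>0$ and $s$, the opponents of $i$ have a *punishment* $\sigma_{-i}$ and there is $N_1$ such that $\gamma_i^N(s,\sigma_i,\sigma_{-i})\le v_i(s)+\varepsilon$ for all $\sigma_i$ and all $N\ge N_1$.

Put $v_i^0=v_i$. For $\lambda\in[0,1)$ define
$$f_i^\lambda(s,x)=\lambda u_i(s,x)+(1-\lambda)Pv_i^\lambda(s,x)-v_i^\lambda(s),\qquad f_i=f_i^0 .$$
Then $|f_i^\lambda|\le1$, $f_i^\lambda\to f_i$ uniformly as $\lambda\to0$, and
$$\max_{a_i}f_i^\lambda(s,x[a_i])\ge0\qquad\text{for all } s,\ x,\ \lambda. \tag{2}$$

Call $s$ *solvable* if there is a uniform equilibrium payoff $z\ge v(s)$ at $s$. An absorbing state is solvable: repeat a Nash equilibrium of its stage game.

The next lemma is essentially due to Alon, Gunby, He, Shmaya and Solan [1].

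**Lemma 1 (blame).** *Fix an initial state and a profile $\sigma$. Let $\mathcal B$ be a set of finite histories of positive probability under $\sigma$, none a prefix of another, with total probability at most $\eta$. There is a map $b:\mathcal B\to I$ such that, under any unilateral deviation of any player $i$, the probability of reaching some $h\in\mathcal B$ with $b(h)\ne i$ is at most $2n^2\sqrt\eta$.*

*Proof.* A deviation of $i$ changes the probability $\mathbf P(h)$ to $\mathbf P(h)\ell_i(h)$. By Kuhn's theorem, the possible vectors $\ell_i$ form a convex set. If two players $i\ne j$ both deviate, the probability becomes $\mathbf P(h)\ell_i(h)\ell_j(h)$, so these numbers sum to at most 1 over $\mathcal B$.

For $\beta\in\Delta(I)^{\mathcal B}$ put
$$\Psi(\beta,\ell)=\sum_i\sum_{h\in\mathcal B}\mathbf P(h)\ell_i(h)\big(1-\beta_h(i)\big).$$
Given $\ell$, let $\beta_h$ select a player $j$ with the largest $\ell_j(h)$. By Cauchy–Schwarz,
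$$\Psi(\beta,\ell)\le\sum_{i\ne j}\sum_h\mathbf P(h)\sqrt{\ell_i(h)\ell_j(h)}\le n^2\sqrt\eta .$$
The function $\Psi$ is affine in each variable and continuous in $\beta$, which ranges over a compact product space. By the Kneser–Fan minimax theorem, one $\beta$ satisfies this bound for all $\ell$. Let $b(h)$ maximize $\beta_h$. Then $b(h)\neq i$ implies $1-\beta_h(i)\ge1/2$, and the lemma follows. ∎

## 3. Plans

Fix $\varepsilon\in(0,1)$. An *$\varepsilon$-plan*, or simply a *plan*, is a rooted tree, possibly infinite. Each node $h$ carries a pair $(s_h,w_h)$, consisting of a state and a *label* $w_h\in[0,1]^I$ with $w_h\ge v(s_h)-\varepsilon$. There are three kinds of nodes.

- A *leaf* has no children and costs 0.
- An *adjustment node* has one child $h'$, with the same state. It costs $\|w_h-w_{h'}\|$. No stage is played there.
- A *play node* carries a profile $x_h\in X$. For each $(a,s')$ with $x_h(a)q(s'\mid s_h,a)>0$ it has a child with state $s'$, reached with that probability. The label $w_h$ must equal the expected label of the child, and we require
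$$Pv_i(s_h,x_h[a_i])\le w_{h,i}+\varepsilon\qquad\text{for all } i\in I,\ a_i\in A_i. \tag{3}$$
For $a_i\in\operatorname{supp}x_{h,i}$, let $Q_{h,i}(a_i)$ be the expected $i$-th coordinate of the child's label, given $a_i$. The node costs $\sum_i\operatorname{Var}_{a_i\sim x_{h,i}}Q_{h,i}(a_i)$.

At play nodes, the lower bound on the label follows from (2) and (3).

We require that the random path from the root reach a leaf almost surely. Let $\operatorname{cost}(\Pi)$ be the expected sum of the costs along this path. A plan with root $(s,w)$ is *admissible* if $w\ge v(s)$. Labels form a martingale apart from adjustments, so
$$\|w_{\rm root}-\mathbf E\,w_{\rm leaf}\|\le\operatorname{cost}(\Pi). \tag{4}$$

We can *graft* a plan with root $(s,w')$ onto a leaf $(s,w)$. The leaf becomes an adjustment node of cost $\|w-w'\|$.

**Lemma 2.** *For each $t$ in a set $S^*\subseteq S$, let $g(t)$ be a uniform equilibrium payoff at $t$. Suppose that for all $\varepsilon,\delta\in(0,1)$ there is an admissible $\varepsilon$-plan from $s$, of cost less than $\delta$, whose leaves all have the form $(t,g(t))$ with $t\in S^*$. Then $s$ is solvable.*

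*Proof.* Take such a plan, with root label $w$. Let $M_i(h)$ be the sum of $Q_{h',i}(a_i)-w_{h',i}$ over the play nodes $h'$ preceding $h$, where $a_i$ is the action taken at $h'$. Let $D(h)$ be the total cost of the adjustment nodes up to and including $h$. Choose $L$ so that the path reaches depth $L$ with probability at most $\delta$.

An *alarm* sounds at the first node $h$ at which some $M_i(h)>\varepsilon$, or $D(h)>\varepsilon$, or the depth is $L$. When the plan is followed, each $M_i$ is a martingale. By the inequalities of Kolmogorov and Markov, the alarm has probability at most
$$\delta/\varepsilon^2+\delta/\varepsilon+\delta\le\eta:=3\delta/\varepsilon^2 .$$

Define $\sigma$ as follows. The players follow the plan until one of these events occurs, in this order of priority.

1. A player uses an action outside the prescribed support. He is punished, with ties broken by index.
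2. The alarm sounds. The player selected by Lemma 1 is punished.
3. A leaf $(t,g(t))$ is reached. The players switch to a profile satisfying (1) for $g(t)$.

This first phase lasts at most $L$ stages. By (4), for large $N$,
$$\gamma_i^N(s,\sigma)\ge w_i-\delta-\eta-\varepsilon-L/N.$$

Now let player $i$ deviate. Let $t$ be the state when the first phase ends. Put $Z=g_i(t)$ in case 3, and $Z=v_i(t)$ otherwise.

Call an action of $i$ *excessive* if it lies outside the support or makes $M_i$ exceed $\varepsilon$. This depends only on the node and on his own action, and an excessive action ends the phase. Let $h^*$ be the node at which he plays an excessive action, if he does. Otherwise let $h^*$ be the node at which the phase ends. Using (3) in the former case and the lower bound on labels in the latter, we get
$$\mathbf EZ\le\mathbf Ew_{h^*,i}+\varepsilon.$$

At a play node, given any action of $i$ in the support, the expected increment of $w_{h,i}-M_i(h)$ is zero. Also $M_i(h^*)\le\varepsilon$, and the adjustments strictly before $h^*$ total at most $\varepsilon$. Summing the increments up to $h^*$ gives $\mathbf Ew_{h^*,i}\le w_i+2\varepsilon$.

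Unless another player is blamed, the expected continuation average of $i$ is at most $Z+\varepsilon$. Hence, for large $N$ and uniformly in the deviation,
$$\gamma_i^N(s,\sigma_i',\sigma_{-i})\le w_i+4\varepsilon+2n^2\sqrt\eta+L/N .$$
For small $\delta$, the vector $w\ge v(s)$ therefore satisfies (1) with $5\varepsilon$. Any limit point of these vectors as $\varepsilon\to0$ shows that $s$ is solvable. ∎

## 4. Reduction to a local statement

**In Sections 4–6 the game has no deterministic cycle.** The parameter $\varepsilon\in(0,1)$ is arbitrary but fixed. Given a set $C\subseteq S$, let $\operatorname{out}(\Pi)$ be the probability that $\Pi$ ends at a leaf whose state is outside $C$.

**Proposition 3.** *Let $C$ be a nonempty set of unsolvable states. Let $W:S\to[0,1]^I$ satisfy $W\ge v$ and be constant on $C$. For every $\delta>0$ there is an admissible plan $\Pi$, starting at some state of $C$, whose leaves all have the form $(t,W(t))$, such that*
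$$\operatorname{cost}(\Pi)<\delta\operatorname{out}(\Pi).$$

We prove this in Sections 5 and 6. The probability $\operatorname{out}(\Pi)$ may be tiny. The next proposition raises it to 1.

**Proposition 4.** *Let $C$ be a set of unsolvable states, and let $g:S\setminus C\to[0,1]^I$ satisfy $g\ge v$. For every $s_0\in S$ there are admissible plans from $s_0$, of arbitrarily small cost, whose leaves all have the form $(t,g(t))$ with $t\notin C$.*

*Proof.* We use induction on $|C|$. If $s_0\notin C$, a single leaf will do. So let $s_0\in C$, and put $Y=\{y\in[0,1]^I:y\ge v(s_0)\}$. For $y\in Y$, a *$y$-plan* is an admissible plan starting in $C$, each of whose leaves is either $(s_0,y)$ or $(t,g(t))$ with $t\notin C$.

*Claim.* For all $y\in Y$ and $\delta>0$, some $y$-plan from $s_0$ has $\operatorname{cost}<\delta\operatorname{out}$.

Suppose this fails for some $y$ and $\delta$. We first show that
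$$\operatorname{cost}(\Pi)\ge\delta\operatorname{out}(\Pi)\quad\text{for every $y$-plan $\Pi$, wherever it starts.} \tag{5}$$
Let $\Pi$ have root $(s,w)$. Apply the induction hypothesis to $C\setminus\{s\}$, extending $g$ by $g(s)=w$. It gives an admissible plan from $s_0$ of cost less than any given $\eta>0$. Graft $\Pi$ onto its leaves $(s,w)$. The result is a $y$-plan from $s_0$ with cost at most $\operatorname{cost}(\Pi)+\eta$ and with $\operatorname{out}\ge\operatorname{out}(\Pi)$. Letting $\eta\to0$ proves (5).

Next apply the induction hypothesis to $C\setminus\{s_0\}$, with $g(s_0)=y$. For each $s\in C$ it gives a $y$-plan $\Pi_s$ from $s$ of cost less than $\eta$. By (5), $\operatorname{out}(\Pi_s)\le\eta/\delta$. By (4), the root label of $\Pi_s$ is within $\eta+\eta/\delta$ of $y$. That label is at least $v(s)$ and $\eta$ is arbitrary, so $y\ge v(s)$ for all $s\in C$.

Proposition 3 therefore applies with $W=y$ on $C$ and $W=g$ elsewhere. Take the plan it provides, and graft $\Pi_s$ onto each leaf $(s,y)$ with $s\in C$. This gives a $y$-plan. The cost grows by at most $2\eta+\eta/\delta$, and $\operatorname{out}$ does not decrease. For small $\eta$ this contradicts (5), and the claim is proved.

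Now fix $\delta>0$. For each $y\in Y$ choose a plan $\Pi^y$ as in the claim, with root label $w^y\in Y$ and with $p^y=\operatorname{out}(\Pi^y)>0$. The open balls with center $y$ and radius $\delta p^y$ cover $Y$. Let $Y_0$ be the set of centers of a finite subcover. Choose $\phi:Y_0\to Y_0$ with
$$\|w^y-\phi(y)\|<\delta p^{\phi(y)}.$$

The map $\phi$ has a cycle. For each $y$ on the cycle, graft $\Pi^y$ onto the leaves $(s_0,\phi(y))$ of $\Pi^{\phi(y)}$, and continue around the cycle indefinitely.

Each use of a plan $\Pi^y$ ends outside $C$ with probability $p^y$. It costs at most $2\delta p^y$, including the adjustment that follows it. So the combined plan ends outside $C$ almost surely. The expected sum of $p^y$ over all uses is therefore 1, and the total cost is at most $2\delta$. ∎

**Proof of Theorem 1.** Let $C$ be the set of all unsolvable states. For $t\notin C$, let $g(t)\ge v(t)$ be a uniform equilibrium payoff at $t$. Proposition 4 holds for every $\varepsilon$, so every state is solvable by Lemma 2. ∎

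## 5. The one-shot profiles

We now prove Proposition 3 by contradiction. Fix $C$, $W$ and $\delta$ for which it fails, and let $y$ be the value of $W$ on $C$.

A *$W$-plan* is a plan starting in $C$ whose leaves all have the form $(t,W(t))$. An adjustment node placed above the root makes any $W$-plan admissible. So every $W$-plan $\Pi$ with root $(s,w)$ satisfies
$$\operatorname{cost}(\Pi)+\|(v(s)-w)^+\|\ge\delta\operatorname{out}(\Pi). \tag{6}$$

### Robust replies

The next lemma gives a player one reply that protects him against $x$ and also against every unilateral departure from $x$.

**Lemma 5.** *Fix a player $j$ and a function $F:A\to[-1,1]$ with $\max_{a_j}F(x'[a_j])\ge0$ for all $x'\in X$. Let $x\in X$ and $m=\max_{a_j}F(x[a_j])$. There is $\xi\in\Delta(A_j)$ such that*

- **(R1)** $F(x[a_j])\ge-2\sqrt m$ *for all* $a_j\in\operatorname{supp}\xi$;
- **(R2)** $F(x[\xi])\ge m^2$;
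- **(R3)** $F(x[\xi,a_i])\ge-4\sqrt m$ *for all* $i\ne j$ *and* $a_i\in A_i$.

We call any such $\xi$ a *robust reply* to $x$ for $F$.

*Proof.* Fix $\tau\in(0,1]$, and let $A^\tau=\{a_j:F(x[a_j])\ge-2\tau\}$. Take weights $z_{i,a_i}\ge0$, for $i\ne j$ and $a_i\in A_i$, with sum $|z|\le1$. Put $t_i=\tau\sum_{a_i}z_{i,a_i}$ and $t=\tau|z|$. Let $x'$ be the profile in which each player $i\neq j$ independently switches from $x_i$ to $a_i$ with probability $\tau z_{i,a_i}$.

Choose $a_j$ with $F(x'[a_j])\ge0$. Someone switches with probability at most $\tau$, so $a_j\in A^\tau$.

Nobody switches with probability at least $1-t$. Player $i$ alone switches with probability between $t_i(1-t)$ and $t_i$. So the law of the set of switchers is within total variation $t^2$ of the law giving mass $1-t$ to $\varnothing$ and $t_i$ to $\{i\}$. Since $2t^2\le2\tau^2|z|$, we get
$$(1-|z|)F(x[a_j])+\sum_{i,a_i}z_{i,a_i}\Big((1-\tau)F(x[a_j])+\tau F(x[a_j,a_i])+2\tau^2\Big)\ge0 .$$

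Such an $a_j\in A^\tau$ exists for every $z$. By the minimax theorem, some $\xi^\tau\in\Delta(A^\tau)$ makes $F(x[\xi^\tau])$ and all the large parentheses nonnegative. Since $F(x[\xi^\tau])\le m$, it follows that
$$F(x[\xi^\tau,a_i])\ge-2\tau-m/\tau .$$

If $m=0$, take a limit point of $\xi^\tau$ as $\tau\to0$. If $m>0$, take $\tau=\sqrt m$ and $\xi=(1-m)\xi^\tau+ma_j^*$, where $F(x[a_j^*])=m$. ∎

### The sets $E(s)$

Fix $\theta\in(0,\varepsilon/2]$ with $(2n+1)\theta<\delta$. For $s\in C$ put
$$p(s,x)=q(S\setminus C\mid s,x),\qquad d_j(s,x)=PW_j(s,x)-y_j+\theta p(s,x).$$
Thus $d_j$ is the one-step gain of player $j$ when leaving $C$ earns a small bonus. It vanishes whenever $p$ does. Since $W\ge v$,
$$y_j+d_j(s,x)-v_j(s)\ge f_j(s,x)\qquad\text{for all }x\in X. \tag{7}$$
The *regret* of $a_j$ at $(s,x)$ is $\max_{b_j}d_j(s,x[b_j])-d_j(s,x[a_j])$.

Let $\lambda=(\lambda_j)\in[0,1)^I$, $s\in C$ and $x\in X$. For player $j$, take $F=f_j^{\lambda_j}(s,\cdot)$ and let $m$ be as in Lemma 5, which applies by (2). We use three definitions.

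- $G_j$ is the set of robust replies to $x$ for $F$ that use only actions of regret at most $\theta$.
- $B_j$ is the set of mixed actions that use only actions of regret 0.
- Player $j$ is *released* if some action $a_j$ with $F(x[a_j])\ge-2\sqrt m$ has regret at least $\theta$.

Put $\Phi_j(x)=\operatorname{conv}(G_j\cup B_j)$ if $j$ is released, and $\Phi_j(x)=G_j$ otherwise.

If $j$ is not released, then by (R1) every robust reply lies in $G_j$. So $\Phi_j(x)$ is always nonempty and convex. As functions of $(F,x)$, the sets $G_j$ and $B_j$ have closed graphs, and being released is a closed condition. Hence $\Phi_j$ has a closed graph in $(F,x)$.

By Kakutani's theorem, the set $E^\lambda(s)$ of fixed points of $\prod_j\Phi_j$ is nonempty and compact. Write $E(s)=E^0(s)$. By the closed graph property,
$$\lambda^k\to0,\quad x^k\in E^{\lambda^k}(s),\quad x^k\to x\qquad\Longrightarrow\qquad x\in E(s). \tag{8}$$

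Let $\Pi(s,x)$ be the tree with one play node $(s,PW(s,x))$, with profile $x$, whose children are leaves $(t,W(t))$. We claim that
$$\text{for } x\in E^\lambda(s),\quad \Pi(s,x)\text{ is a $W$-plan of cost at most } 2n\theta\, p(s,x). \tag{9}$$
Indeed, $x$ uses only actions of regret at most $\theta$. So
$$Pv_j(s,x[a_j])\le PW_j(s,x[a_j])\le PW_j(s,x)+2\theta,$$
which gives (3). For $a_j\sim x_j$, the variable $V=PW_j(s,x[a_j])-y_j$ ranges over an interval of length at most $2\theta$, and $|V|\le p(s,x[a_j])$. Therefore
$$\operatorname{Var}V=\mathbf E[(V-\mathbf EV)V]\le2\theta\,\mathbf E|V|\le2\theta p(s,x).$$

Put $m_j(s,x)=\max_{a_j}f_j(s,x[a_j])\ge0$. Call $a_j$ *sound* at $(s,x)$ if $f_j(s,x[a_j])\ge0$. Let $S_j$ be the set of states $s\in C$ at which, for some $x\in E(s)$, player $j$ has a sound action $a_j$ with $p(s,x[a_j])>0$.

**Lemma 6.** *Let $s\in C$ and $x\in E(s)$.*

**(a)** $p(s,x)=0$.

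**(b)** $d_j(s,x[a_j])\le0$ *for all $j$ and $a_j$.*

**(c)** *If $s\notin S_j$ and $m_j(s,x)=0$, then $j$ is not released at $\lambda=0$. Moreover, $f_j(s,x)\ge0$, and $f_j(s,x[a_i])\ge0$ for all $i\ne j$ and all $a_i$.*

*Proof.* We omit the argument $s$ from $p$, $d$, $f$, $m$ and $P$.

(a) By (7) and (R2), every $\xi\in G_j$ satisfies $y_j+d_j(x[\xi])\ge v_j(s)$. By (7) and (2), so does every $\xi\in B_j$. Hence $PW(x)\ge v(s)-\theta p(x)$. Now (6) and (9) give $(2n+1)\theta p(x)\ge\delta p(x)$, so $p(x)=0$.

(b) By (a), $d_j(x)=0$. Since $x_j$ uses only actions of regret at most $\theta$, we have $d_j(x[a_j])\le\theta$ for all $j$ and $a_j$.

First consider a player $k$ with $y_k=v_k(s)$. By (7), $d_k\ge f_k$ at every profile. We show that $x_k\in G_k$.

If not, then $k$ is released, and $x_k$ puts positive weight on an action of regret 0. By (a), that action has $d_k=0$. So $\max_{a_k}d_k(x[a_k])=0$, and hence $m_k(x)=0$. But then every action with $f_k\ge0$ has regret 0, so $k$ is not released, a contradiction.

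Now (R2) gives $m_k(x)^2\le f_k(x)\le d_k(x)=0$. So (R3) gives
$$d_k(x[a_j])\ge0\qquad\text{for all } j\ne k \text{ and all } a_j. \tag{10}$$

Suppose that $d_j(x[a_j])>0$ for some $j$ and $a_j$. Then $\rho=p(x[a_j])>0$. Let $x^\eta=x[(1-\eta)x_j+\eta a_j]$, so that $p(x^\eta)=\eta\rho$.

For small $\eta>0$, every player $k$ satisfies $y_k+d_k(x^\eta)\ge v_k(s)$. This is clear for $k=j$. It follows from continuity if $y_k>v_k(s)$, and from (10) in the remaining case. Thus $PW(x^\eta)\ge v(s)-\theta\eta\rho$.

For small $\eta$, the tree $\Pi(s,x^\eta)$ satisfies (3), because $Pv_k(x[a_k])\le y_k+\theta$ for all $k$ and $a_k$. The number $|PW_j(x[a_j])-y_j|=|d_j(x[a_j])-\theta\rho|$ is at most $\theta$, and it is also at most $\rho$. So player $j$ contributes at most $\eta\theta\rho$ to the cost. For $k\ne j$ we have $|Q_k-y_k|\le\eta$ on $\operatorname{supp}x_k$, so player $k$ contributes at most $\eta^2$.

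Now (6) gives $2\theta\eta\rho+n\eta^2\ge\delta\eta\rho$, which is false for small $\eta$.

(c) Since $s\notin S_j$, every sound action of $j$ has $p=0$, and hence $d_j=0$. By (b), its regret is 0. As $m_j(x)=0$, player $j$ is not released. So $x_j\in G_j$, and (R2) and (R3) give the inequalities. ∎

## 6. Communicating sets

For $s\in C$, $x\in E(s)$ and $a\in A$, consider the perturbed profile $((1-\eta)x_i+\eta a_i)_{i\in I}$. Let $\operatorname{Succ}(s,x,a)$ be the set of states that it reaches from $s$ in one step with positive probability. This set does not depend on $\eta\in(0,1)$.

Given a nonempty $T\subseteq C$, draw an edge from $s\in T$ to $s'$ whenever $s'\in\operatorname{Succ}(s,x,a)\subseteq T$ for some $x\in E(s)$ and $a\in A$. Call $T$ *communicating* if this graph on $T$ is strongly connected. Singletons count as communicating. Call $T$ *closed* if $q(T\mid s,x)=1$ for all $s\in T$ and $x\in E(s)$.

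In a communicating set, the players can *travel* to any $t\in T$. At each state $s\ne t$ they use the perturbed profile belonging to the first edge of a shortest path to $t$. Play stays in $T$ and reaches $t$ in finite expected time. The profile used at $s$ can be taken arbitrarily close to $E(s)$.

The next lemma is the only place where we use the absence of deterministic cycles.

**Lemma 7 (lotteries).** *Let $T$ be closed and communicating, and let $c\in\mathbb R^I$ satisfy*
$$Pv_i(s,x[a_i])\le c_i+\varepsilon/2\qquad\text{for all } s\in T,\ x\in E(s),\ i,\ a_i. \tag{11}$$
*For $l=1,\dots,L$, let $t_l\in T$ and $b_l\in[0,1]^I$, with $b_l\ge c-\varepsilon/4$. Let $\mu$ be a probability vector on these indices. From any state of $T$ there is a plan of cost 0, with root label $\sum_l\mu_lb_l$, that selects $l$ with probability $\mu_l$ and then ends at a leaf $(t_l,b_l)$.*

*Proof.* The plan keeps a current probability vector $\mu'$, initially $\mu$, and uses the label $\sum_l\mu'_lb_l$. While $\mu'$ is not a point mass, the players use some profile in $E(s)$ at the current state $s$. Let $a$ be the realized action profile.

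If $q(\cdot\mid s,a)$ is a point mass, leave $\mu'$ unchanged. Otherwise choose a state $t$ with $\pi=q(t\mid s,a)\in(0,1)$, and two indices $k\neq l$ in the support of $\mu'$. When the next state is $s'$, replace $\mu'$ by
$$\mu'+\kappa\,(\mathbf 1_{\{s'=t\}}-\pi)(e_k-e_l),$$
where $e_k,e_l$ are unit vectors and $\kappa>0$ is the largest number for which both possible outcomes are probability vectors.

Given $a$, the expected change in $\mu'$ is zero, so these nodes cost 0. The support of $\mu'$ never grows, and one of the two outcomes shrinks it.

States of $T$ are unsolvable, hence nonabsorbing. Since there is no deterministic cycle, an update occurs at least once in every $|T|$ stages. Each update shrinks the support with probability bounded away from zero. So $\mu'$ almost surely becomes a point mass. As $\mu'$ is a martingale, it becomes $e_l$ with probability $\mu_l$.

The players then travel to $t_l$ with constant label $b_l$. If the perturbations are small enough, (11) gives (3) at all these nodes. ∎

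For a closed set $T$, let $\mathcal U(T)$ be the set of vectors $\sum_{s\in T}\pi(s)u(s,x(s))$, where $x(s)\in E(s)$ for each $s\in T$ and $\pi$ is an invariant distribution of the resulting chain on $T$. This set is nonempty and compact.

**Lemma 8 (staying).** *Let $T$ be closed and communicating. Suppose that $v\equiv c$ on $T$, and that $Pv_i(s,x[a_i])\le c_i$ for all $s\in T$, $x\in E(s)$, $i$ and $a_i$. Then no $z\in\operatorname{conv}\mathcal U(T)$ satisfies $z\ge c$.*

*Proof.* We show that such a $z$ would be a uniform equilibrium payoff at the states of $T$, contrary to their being unsolvable. Fix $\zeta>0$.

Decompose the invariant distributions into ergodic ones. This gives a convex combination $z=\sum_l\mu_lz^l$, where $z^l$ is the long-run payoff from some state $t_l\in T$ under a stationary profile $x^l$ with $x^l(s)\in E(s)$.

Let the players cycle through the indices $l$. For each $l$ they travel to $t_l$ and then play $x^l$ for $\lceil\mu_lM\rceil$ stages. Take the perturbations so small that every profile $x$ used satisfies $Pv_i(s,x[a_i])\le c_i+\zeta$ for all $i$ and $a_i$.

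The cycles, measured from the start of one $x^1$-phase to the next, are i.i.d. Their expected travel time is bounded independently of $M$. By the renewal-reward theorem, the running average payoff converges almost surely to a constant, which tends to $z$ as $M\to\infty$.

Choose $\eta\in(0,\zeta]$ with $2n^2\sqrt\eta\le\zeta$. Then choose $M$ and $L$ so that, with probability at least $1-\eta$, the running average is within $\zeta$ of $z$ at all stages from $L$ on. Sound an alarm after the first stage from $L$ on at which this fails. As in Lemma 2, punish a player who leaves the prescribed support, and otherwise, after an alarm, punish the player selected by Lemma 1.

Without deviations, $\gamma_i^N\ge z_i-2\zeta$ for $N\ge L$.

Let player $i$ deviate, and let $\tau\le\infty$ be the last stage before a punishment starts. His total payoff in the first $\tau\wedge N$ stages is at most $(\tau\wedge N)(z_i+\zeta)+L$.

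If he stays in the support at stage $\tau$, the next state is in $T$, where $v_i=c_i$. If he leaves the support, then given the history and his action, the expected value of $v_i$ at the next state is at most $c_i+\zeta$. So his expected total payoff after stage $\tau$ is at most
$$\mathbf E[(N-\tau)^+]\,(c_i+2\zeta)+N_1+\zeta N .$$
Here $N_1$ is the horizon needed by the $\zeta$-punishments, and $\zeta N$ covers the event that another player is blamed. Since $c\le z$, his average payoff is at most $z_i+3\zeta+(L+N_1)/N$. As $\zeta$ is arbitrary, $z$ is a uniform equilibrium payoff. ∎

### Blocks

A *block* is a communicating set $T\subseteq C$ in which every player $j$ is of one of two types:

- *active*: $\max_Tv_j$ is attained at a state of $T\cap S_j$;
- *passive*: $T\cap S_j=\varnothing$, and $v_j$ has a constant value $v_j(T)$ on $T$.

Every singleton is a block.

**Lemma 9 (leaving).** *For every block $T$ there is a nonempty set $O\subseteq C\setminus T$ with the following properties.*

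- **(O1)** *For each $t\in O$ there are $s\in T$, $x\in E(s)$ and $a\in A$ with $t\in\operatorname{Succ}(s,x,a)\subseteq T\cup O$.*
- **(O2)** *If $j$ is passive and $v_j\le v_j(T)$ on $O$, then $v_j=v_j(T)$ on $O$.*

*Proof.* For $s\in T$ and $x\in E(s)$, let $\mathcal X(s,x)$ consist of $x$ and all profiles $x[a_i]$, $i\in I$, such that $a_i$ is sound and $p(s,x[a_i])=0$.

**Case 1: for some $(s,x)$, a profile in $\mathcal X(s,x)$ leaves $T$ with positive probability.**

Fix this pair. Let $O$ be the set of states outside $T$ that some profile in $\mathcal X(s,x)$ reaches from $s$ with positive probability. By Lemma 6(a), $O\subseteq C$. For (O1), take $a\in\operatorname{supp}x$, or $a=(a_i,a_{-i})$ with $x[a_i]\in\mathcal X(s,x)$ and $a_{-i}\in\operatorname{supp}x_{-i}$.

For (O2), let $j$ be passive with $v_j\le v_j(T)$ on $O$. Then $f_j\le0$ on $\mathcal X(s,x)$. Since $s\notin S_j$, this set contains $x[a_j]$ for every sound $a_j$. So $m_j(s,x)=0$. By Lemma 6(c) and the definition of soundness, $f_j\ge0$ on $\mathcal X(s,x)$. This forces $v_j=v_j(T)$ on $O$.

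**Assume from now on that Case 1 does not hold.** Then $T$ is closed, and every sound action that can leave $T$ has $p>0$. In particular, the sound actions of a passive player $j$ keep the play in $T$. So $m_j(s,x)=0$, and Lemma 6(c) applies to $j$, for all $s\in T$ and $x\in E(s)$.

**Case 2: the set $J$ of active players is nonempty.** We show that this contradicts (6).

*Step 1: an exit for each active player.* Let $i\in J$ and $\bar v_i=\max_Tv_i$. Consider the triples $(s,x,a_i)$ with $s\in T$, $x\in E(s)$, $a_i$ sound, and $\rho=q(S\setminus T\mid s,x[a_i])>0$. For such a triple, let $r\in[0,1]^I$ be the expected value of $W$ at the next state, given that this state is outside $T$.

Every such triple has $p(s,x[a_i])>0$. Lemma 6(b) gives $\rho(r_i-y_i)\le-\theta p(s,x[a_i])$, so $r_i<y_i$.

Since $i$ is active, some triple has $v_i(s)=\bar v_i$. For that triple, soundness gives $\bar v_i\le(1-\rho)\bar v_i+\rho r_i$, so $r_i\ge\bar v_i$.

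We can therefore choose a triple $(s^i,x^i,a_i)$, with associated $\rho^i$ and $r^i$, such that $r^i_i\ge\bar v_i$ and $r^i_i$ is within $\varepsilon/2$ of the supremum of $r_i$ over all triples. Define
$$c_i=r_i^i\quad(i\in J),\qquad c_j=v_j(T)\quad(j\notin J).$$
This vector has three properties.

- We have $v(s)\le c\le y$ for $s\in T$, and $c_i<y_i$ for $i\in J$.
- Condition (11) holds. An action of player $i$ that is unsound, or keeps the play in $T$, gives $Pv_i\le\max_Tv_i\le c_i$. Any other action belongs to a triple, and gives $Pv_i\le\max(\bar v_i,r_i)\le c_i+\varepsilon/2$.
- We have $r^i_j\ge c_j$ for $i\in J$ and $j\notin J$. This follows from $f_j(s^i,x^i[a_i])\ge0$, which is Lemma 6(c), and from $W\ge v$.

*Step 2: an orbit on the boundary of an orthant.* Put
$$\mathcal Z=\{z\in[0,1]^I:\ z\ge c,\ \text{and } z_i=c_i\text{ for some } i\in J\}.$$
Fix a small $\eta>0$. Given $z\in\mathcal Z$, choose $i\in J$ with $z_i=c_i$, and put $b=(1-\eta)z+\eta r^i$. Then $b_i=c_i$ and $b\ge c-\eta$, and $b_j\ge c_j$ for $j\notin J$.

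Let $\chi\in[0,1]$ be the least number such that
$$z^+:=(1-\chi)b+\chi y\ge c .$$
If $\chi=0$, then $z_i^+=c_i$. If $\chi>0$, then $z^+_k=c_k$ for some $k$ with $b_k<c_k$, and this $k$ lies in $J$. In both cases $z^+\in\mathcal Z$.

*Step 3: one round.* From any state of $T$ we build a plan with root label $z^+$. By Lemma 7, at no cost, it reaches a leaf $(s^i,y)$ with probability $\chi$, and a node $(s^i,b)$ with probability $1-\chi$.

Make the latter a play node. There the players use $x^i$, except that player $i$ switches to $a_i$ with probability $\eta/\rho^i$. The play leaves $T$ with probability $\eta$. Children with state $t\notin T$ are leaves $(t,W(t))$. Children with state in $T$ get label $z$, and we call them *continuation leaves*.

The expected label of the child is $b$. For small $\eta$, independently of $z$, (11) gives (3). Since $z_i=r_i^i=c_i$, the function $Q_i$ is constant. For $k\neq i$ we have $|Q_k-z_k|\le\eta/\rho^i$. So the round costs at most $K\eta^2$, where $K=n/\min_{i\in J}(\rho^i)^2$. It reaches a continuation leaf with probability at most $1-\eta$.

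*Step 4: chaining the rounds.* Put $z^0=c$ and $z^{k+1}=(z^k)^+$. Chain the rounds with root labels $z^R,z^{R-1},\dots,z^1$ through their continuation leaves. Adjust the last continuation leaves from $z^0$ to $y$. The result is an admissible $W$-plan $\Pi$. The expected number of rounds played is at most $1/\eta$, so
$$\operatorname{cost}(\Pi)\le K\eta+(1-\eta)^R .$$

All leaves with state in $C$ have label $y$, and $z^R\in\mathcal Z$. So (4) gives
$$0<\min_{i\in J}(y_i-c_i)\le\|z^R-y\|\le\operatorname{cost}(\Pi)+\operatorname{out}(\Pi).$$
Take $\eta$ small and then $R$ large. The cost tends to 0, while $\operatorname{out}(\Pi)$ stays bounded away from 0. This contradicts (6), so Case 2 cannot occur.

**Case 3: all players are passive.**

Now $v$ equals a constant vector $c$ on $T$, and the hypotheses of Lemma 8 hold. By Lemma 6(c), nobody is released at $\lambda=0$ at any $s\in T$ and $x\in E(s)$. Being released is a closed condition, so by (8) the same is true on $E^\lambda(s)$ for small $\lambda$. By (R2),
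$$f_j^{\lambda_j}(s,x)\ge0\qquad\text{for all } j,\ s\in T,\ x\in E^\lambda(s),\text{ and all small }\lambda. \tag{12}$$

Consider sequences $x^k\in E^{\lambda^k}(s)$ with $s\in T$, $\lambda^k\to0$ and $q(S\setminus T\mid s,x^k)>0$. Let $\mathcal N\subseteq\Delta(S\setminus T)$ be the set of all limits, along such sequences, of the law of the next state given that it lies outside $T$. This set is compact and may be empty. For a distribution $\nu$, write $\nu v=\sum_t\nu(t)v(t)$.

*Step 1: some $\nu\in\operatorname{conv}\mathcal N$ satisfies $\nu v\ge c$.*

Suppose not. With Lemma 8, this means that both compact convex sets $\operatorname{conv}\mathcal U(T)$ and $\{\nu v:\nu\in\operatorname{conv}\mathcal N\}$ miss the orthant $c+\mathbb R_+^I$. Separate each strictly from the orthant, and perturb the separating vectors slightly. We obtain $\alpha,\beta\in(0,\infty)^I$ and $\kappa>0$ such that
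$$\alpha\cdot(z-c)\le-\kappa\quad(z\in\mathcal U(T)),\qquad\beta\cdot(\nu v-c)\le-\kappa\quad(\nu\in\mathcal N). \tag{13}$$

For small $\tau>0$, give player $j$ the discount rate $\lambda_j=\tau\alpha_j/\beta_j$. Choose $x(s)\in E^\lambda(s)$ for each $s\in T$. Let $\rho_s$ be the probability of leaving $T$ from $s$ under $x(s)$. When $\rho_s>0$, let $\nu_s$ be the law of the next state given that the play leaves. Terms with $\rho_s=0$ are omitted below.

Let $\pi$ be an invariant distribution of the chain on $T$ in which every transition out of $T$ is replaced by staying put. By invariance,
$$\sum_s\pi(s)f_j^{\lambda_j}(s,x(s))=\lambda_j\sum_s\pi(s)\big(u_j-Pv_j^{\lambda_j}\big)(s,x(s))+\sum_s\pi(s)\rho_s\big(\nu_sv_j^{\lambda_j}-v_j^{\lambda_j}(s)\big).$$

Let $\tau\to0$ along a sequence on which $x$, $\pi$ and the $\nu_s$ converge. By (8) and closedness of $T$, each $\rho_s$ tends to 0. Hence $Pv_j^{\lambda_j}(s,x(s))\to c_j$, and $\sum_s\pi(s)u(s,x(s))$ tends to some $z\in\mathcal U(T)$. The limits of the $\nu_s$ lie in $\mathcal N$.

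Multiply the identity by $\beta_j$, sum over $j$, and use (12) and (13):
$$0\le\tau\big(-\kappa+o(1)\big)+\sum_s\pi(s)\rho_s\big(-\kappa+o(1)\big).$$
The right side is negative for small $\tau$. This contradiction proves Step 1.

Write $\nu=\sum_l\omega_l\nu_l$, with $\omega_l>0$ and $\nu_l\in\mathcal N$. Let $s_l$ and $(x_l^k)_k$ be a state and a sequence that define $\nu_l$. Let $\rho_l^k>0$ be the corresponding probabilities of leaving $T$, and let $\nu_l^k\to\nu_l$ be the conditional laws. By (8), we may assume $x_l^k\to x_l\in E(s_l)$. Then $\rho_l^k\to0$.

*Step 2: $\nu$ is supported in $C$.*

Put
$$\rho^k=\Big(\sum_l\omega_l/\rho_l^k\Big)^{-1},\qquad \mu_l^k=\rho^k\omega_l/\rho_l^k,\qquad\nu^k=\sum_l\omega_l\nu_l^k .$$
The root labels of the plans $\Pi(s_l,x_l^k)$ tend to $y\ge c$. So for large $k$, Lemma 7 lets us select $l$ with probability $\mu_l^k$ and then run $\Pi(s_l,x_l^k)$.

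The resulting $W$-plan has $\operatorname{out}=\rho^k\nu^k(S\setminus C)$. By (9), its cost is at most $2n\theta\operatorname{out}$. Since $\nu W\ge\nu v\ge c$, its root label satisfies
$$(1-\rho^k)y+\rho^k\,\nu^kW\ge c-o(\rho^k).$$
Divide (6) by $\rho^k$ and let $k\to\infty$. We get $2n\theta\,\nu(S\setminus C)\ge\delta\,\nu(S\setminus C)$, so $\nu(S\setminus C)=0$.

*Step 3: the set $O=\operatorname{supp}\nu$ works.*

Property (O2) follows from $\nu v\ge c$.

For (O1), let $t\in O$ and choose $l$ with $\nu_l(t)>0$. Along a subsequence, there is a fixed $a\in A$ with $q(t\mid s_l,a)>0$ such that $x_l^k(a)/\rho_l^k$ is bounded away from 0.

Let $b\in A$ satisfy $b_i\in\operatorname{supp}x_{l,i}\cup\{a_i\}$ for all $i$. Each ratio $x^k_{l,i}(b_i)/x^k_{l,i}(a_i)$ is bounded away from 0 for large $k$, and so is $x^k_l(b)/\rho_l^k$. Hence every state outside $T$ that $b$ can reach from $s_l$ has positive mass under $\nu_l$. Therefore $t\in\operatorname{Succ}(s_l,x_l,a)\subseteq T\cup O$. ∎

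**Proof of Proposition 3.** Among all partitions of $C$ into blocks, take one with the fewest parts. For each part $T$, let $O(T)$ be given by Lemma 9. Draw an arrow $T\to T'$ if $O(T)$ meets $T'$.

Every part has an arrow to a different part. So there is a strongly connected family $\mathcal T$ of at least two parts with no arrow leaving it. Let $U$ be its union. Then $O(T)\subseteq U$ for all $T\in\mathcal T$, and $U$ is communicating by (O1).

We show that $U$ is a block. Fix a player $j$, and let $\bar v=\max_Uv_j$. If $\bar v$ is attained in $U\cap S_j$, then $j$ is active in $U$.

Otherwise, let $T\in\mathcal T$ be a part in which $\bar v$ is attained. Player $j$ cannot be active in $T$, so he is passive there, with $v_j(T)=\bar v$. By (O2), $v_j=\bar v$ on $O(T)$. So $\bar v$ is attained in every successor of $T$. By strong connectivity, $j$ is passive with value $\bar v$ in every part of $\mathcal T$. Hence he is passive in $U$.

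Replacing the parts in $\mathcal T$ by $U$ gives a partition into fewer blocks. This contradiction proves Proposition 3 and completes the proof of Theorem 1. ∎

## 7. Proofs of Theorems 2 and 3

**Proof of Theorem 2.** Let $\pi$ be the law of the coin. The game with the coin is itself a finite stochastic game. Its state set is $S\times\{0,1\}$, its payoffs are those of the original game, and its transitions are
$$q'\big((s',\omega')\mid(s,\omega),a\big)=q(s'\mid s,a)\,\pi(\omega').$$
No transition has probability 1, so Theorem 1 gives a uniform equilibrium payoff at $(s,0)$. The players use the corresponding profiles, treating the first toss as 0.

If the public signal is uniform on $[0,1]$, they use its first binary digit as a fair coin. The other digits are independent of that digit and are ignored by the other players. To a deviator they are only a randomization device, so by Kuhn's theorem they create no new profitable deviation. ∎

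**Proof of Theorem 3.** We use a jointly controlled lottery [2]. At each stage, the two players choose their bits uniformly and independently of everything else. All players follow a profile from Theorem 2 for a fair coin, taking the sum of the two bits modulo 2 as the toss for the next stage.

Under any unilateral deviation, at least one of the two bits is chosen as prescribed. So the sum is uniform, and it is independent of the past, the original actions, the next state and the deviator's own choices.

If the deviator is one of the two players, the other player's bit is determined by his own bit and the sum. If he is another player, the bits tell him only the sum and one further independent uniform bit. In both cases he could reproduce his deviation in the coin game by private randomization. So (1) carries over. ∎

## References

1. N. Alon, B. Gunby, X. He, E. Shmaya, E. Solan. Identifying the deviator. arXiv:2203.03744.
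2. R. J. Aumann, M. Maschler. *Repeated Games with Incomplete Information*. MIT Press, 1995.
3. J.-F. Mertens, A. Neyman. Stochastic games. *Int. J. Game Theory* 10 (1981).
4. O. Munk, E. Solan. Sunspot equilibrium in positive recursive two-dimensions quitting absorbing games. arXiv:2001.03094.
5. A. Neyman. Stochastic games: existence of the minmax. In A. Neyman and S. Sorin (eds.), *Stochastic Games and Applications*, Kluwer, 2003, 173–193.
6. A. Neyman. Lim-average equilibrium in stochastic games. arXiv:2612.15000.
7. R. S. Simon. The structure of non-zero-sum stochastic games. *Adv. Appl. Math.* 38 (2007).
8. R. S. Simon, E. Solan, G. Tomkowicz. Multiplayer stopping games with a conditionally atomless filtration. arXiv:2611.07184.
9. E. Solan. Three-player absorbing games. *Math. Oper. Res.* 24 (1999).
10. E. Solan. Acceptable strategy profiles in stochastic games. arXiv preprint, August 2016; *Games Econ. Behav.* 108 (2018).
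11. E. Solan, O. N. Solan. Quitting games and linear complementarity problems. arXiv:1707.02598.
12. E. Solan, O. N. Solan. Sunspot equilibrium in positive recursive general quitting games. arXiv:1803.00878.
13. E. Solan, O. N. Solan, R. Solan. Jointly controlled lotteries with biased coins. *Games Econ. Behav.* 119 (2020).
14. E. Solan, N. Vieille. Quitting games. *Math. Oper. Res.* 26 (2001).
15. E. Solan, N. Vieille. Correlated equilibrium in stochastic games. *Games Econ. Behav.* 38 (2002).
16. E. Solan, N. Vieille. Undiscounted equilibrium in positive recursive absorbing games with non-rectangular absorption structure. arXiv:2512.04306.
17. N. Vieille. Two-player stochastic games I: a reduction; II: the case of recursive games. *Israel J. Math.* 119 (2000), 55–91 and 93–126.
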